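\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}\def\cE{{\mathcal E}}\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}\def\cR{{\mathcal R}}\def\cX{{\mathcal X}}
\def\fS{{\mathfrak S}}\def\fd{{\mathfrak d}}\def\ep{\varepsilon}
\def\Id{{\rm Id}}\def\Op{{\rm Op}}\def\one{{\bf 1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Breathers on a stable background]{Quasi-periodic and almost periodic
breathers on a stable background: invariant tori in the presence of a phonon band}
\author{Claude}
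\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fontich, de la Llave and Sire constructed breathers with finitely and
infinitely many frequencies in lattices whose resting sites sit at a
hyperbolic equilibrium. We construct such solutions around a \emph{stable}
equilibrium, for Klein--Gordon lattices in any dimension $N\ge3$. The $\phi^4$
and sine-Gordon lattices on $\Z^3$ are included. Infinitely many harmonics of
the motion then lie in the continuous spectrum. The tails belong to the weak
space $\ell^{2N/(N-1),\infty}$, as a spherical wave does. For small coupling,
almost every infinite sequence of frequencies in a fixed interval is realized,
with amplitudes that do not tend to zero.

The proof combines an endpoint estimate for the lattice resolvent, a radiation
condition under which waves scattered far away do not return, and an
\emph{a posteriori} KAM theorem for reversible equations that are nonlocal in
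time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper constructs invariant tori for the Klein--Gordon lattice
\begin{equation}\label{KG}
\ddot q_x+W'(q_x)=\ep(\Delta q)_x,\qquad
(\Delta q)_x=\sum_{|y-x|=1}(q_y-q_x),\qquad x\in\Z^N .
\end{equation}
On these tori some sites, the \emph{centers}, oscillate with rationally
independent frequencies and amplitudes of order one. The other sites stay near
the equilibrium $q=0$ and approach it far from the centers.

Fontich, de la Llave and Sire \cite[Theorems 3.6 and 3.11]{FLS} obtained such
tori, for a class of lattices containing \eqref{KG}, when $q=0$ is hyperbolic.
They proved an \emph{a posteriori} theorem and used it to add distant breathers
one at a time. In the limit they realized almost every infinite sequence of
frequencies. Hyperbolicity means that the resting sites are at a maximum of
$W$, and its role is to prevent the propagation of waves
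\cite[Remark 1.1]{FLS}.

Here we put the resting sites at a minimum of $W$, say $W''(0)=1$. The
linearized lattice has the band of frequencies $[1,\sqrt{1+4N\ep}\,]$. If
$\omega$ has at least two rationally independent components, the numbers
$\omega\cdot k$ are dense in the band. No choice of $\omega$ avoids these
resonances, and for this reason quasi-periodic breathers are generally expected
not to exist \cite{FW}. Yuan \cite[Problem 3]{Y12} asks whether there can be
KAM tori when the linearized operator has an interval of continuous spectrum.

We show that for $N\ge3$ the tori exist, if they are allowed to decay at the
rate of a spherical wave. Theorem~\ref{main} gives both the quasi-periodic and
the almost periodic conclusions of \cite{FLS} on the stable background, for
potentials with $W'''(0)=0$. The solutions are standing waves: what the centers
radiate is compensated by waves that arrive from infinity.

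Periodic breathers on a stable background are due to MacKay and Aubry
\cite{MA}. The constructions with several frequencies that we know avoid the
resonances with the band. In \cite{Y02,GVY} the coupling has no quadratic part,
so that the band is a point. In \cite{BV} a symmetry removes the resonant
harmonics, and in \cite{FSW} the medium is random. The recent papers
\cite{CGP,TL,DFP} construct tori of full dimension, which have no normal
spectrum, under decay assumptions on the perturbation or on the masses. Closest
in spirit to our result are the weakly localized breathers of wave equations on
$\R^N$ found by Scheider and Mandel \cite{Sch,MS}. Those are periodic in time,
so there are no small divisors and the harmonics do not accumulate at the
thresholds of the spectrum.

We keep the plan of \cite{FLS}: an \emph{a posteriori} theorem, a coupling
lemma and a passage to the limit. We solve for the resting sites in terms of
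the centers, and this meets three difficulties.

First, for $N=3$ a tail of size $|x|^{-1}$ creates a potential of size
$|x|^{-2}$. This is critical at the thresholds, so we cannot lose even a
logarithm in the decay, although the Fermi surfaces have points of zero
curvature. We prove the endpoint estimate with a constant that is an integrable
function of the energy (Proposition~\ref{resolvent}).

Second, the equation for the centers has memory. With the usual Green's
function a wave can travel a distance $r$, scatter off the tail and come back
after a time of order $r$. This leaves too little regularity in the frequency
for a KAM argument. We use instead a Green's function that sends the waves
created at a distant point away from the centers (Section~\ref{sec:inverse}).
It is not symmetric, so the reduced equation loses its variational structure.
It remains reversible, which suffices (Theorem~\ref{apost}).

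Third, a new center at distance $D$ receives the radiation of the old ones with
only polynomially small amplitude, and with a delay of order $D$. We change the
radiation condition at each stage so that this wave vanishes near the new
center (Lemma~\ref{glue}).

\begin{remark}
Theorem~\ref{main} does not contain the results of \cite{FLS}, which allow any
$N$, long range couplings and several degrees of freedom per site, and give
summable tails. We do not treat $N=1,2$. Nor do we treat $W'''(0)\ne0$, where
the displacement of the neighbors of a center acts on the phonons as a
potential comparable to the width of the band. We make no claim of uniqueness
or of finite energy.
\end{remark}

\section{Basic setup and preliminaries}

Throughout, $N\ge3$, $0<\ep\le 1/(32N)$, $\T=\R/2\pi\Z$ and $\jp x=1+|x|$. We
write $B(c,r)$ for a closed Euclidean ball in $\Z^N$ and $\one_A$ for
multiplication by the indicator of $A$. The sign $\lesssim$ hides a constant.

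\subsection{Function spaces}
We use the Lorentz spaces $\ell^{p,r}(\Z^N)$, with norms that are monotone in
$|u|$. We set
\[
p_N=\frac{2N}{N-1},\qquad X=\ell^{p_N,\infty}\subset\ell^{3,\infty},\qquad
Y=\ell^{6/5,6}.
\]
The elements of $X$ tend to zero at infinity. For $p_1>1$ and
$\vartheta=1-1/p_1$ we have
\begin{equation}\label{holder}
\begin{gathered}
\|uv\|_{3/2,\infty}\lesssim\|u\|_X\|v\|_X,\qquad
\|Vw\|_Y\lesssim\|V\|_{3/2,\infty}\|w\|_6,\\
\|Vw\|_{p_1}\lesssim\|V\|_{3/2,\infty}\|w\|_X^{1-\vartheta}\|w\|_6^{\vartheta}.
\end{gathered}
\end{equation}
These follow from H\"older's inequality in Lorentz spaces and from
$\|F\|_{p_1}\lesssim\|F\|_{1,\infty}^{1-\vartheta}\|F\|_\infty^\vartheta$.

If $u(\theta)=\sum_{k\in\Z^d}u_ke^{ik\cdot\theta}$ takes values in a Banach
space $\mathsf B$, we put
\[
\|u\|_{\mathsf B,\rho,s}=\sum_k e^{\rho|k|}\jp k^s\|u_k\|_{\mathsf B},\qquad
|k|=|k_1|+\dots+|k_d|.
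\]
We omit $s$ when it is zero, and $\mathsf B$ when it is finite dimensional. We
write $\partial_\omega=\omega\cdot\partial_\theta$.

\subsection{The phonon band}
The symbol of $-\Delta$ is $h(\xi)=\sum_j(2-2\cos\xi_j)$. Its critical points
are non-degenerate, and its critical values $0,4,\dots,4N$ are the
\emph{thresholds}. To a time frequency $\lambda\in\R$ we associate
\[
E(\lambda)=\frac{\lambda^2-1}{\ep},\qquad
\fd(\lambda)=\min\Big(1,\min_{0\le j\le N}\big||\lambda|-\sqrt{1+4j\ep}\,\big|\Big).
\]
Then
\begin{equation}\label{Elambda}
|E(\lambda)-4j|\ge\fd(\lambda)/\ep\quad(0\le j\le N),\qquad
|E'|+|E''|\le 2|E|/\fd .
\end{equation}
Let $G^\pm(E)=(-\Delta-E\mp i0)^{-1}$, with convolution kernel $G^\pm(E;x)$.
The following is proved in Appendix~\ref{app}.

\begin{pro}\label{resolvent}
{\rm(a)} $G^\pm(E;x)$ is continuous in $E$. Uniformly in $E\in\R$,
\[
\|G^\pm(E)\|_{Y\to\ell^6}\lesssim1,\qquad\|G^\pm(E;\cdot)\|_5\lesssim1,\qquad
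|G^\pm(E;x)|\lesssim\jp x^{-1/2}.
\]
{\rm(b)} There are $p_1\in(1,6/5)$ and a locally integrable function
$\Theta:\R\to[1,\infty]$, equal to $1$ for $|E|\ge16N$, such that
$\|G^\pm(E)\|_{\ell^{p_1}\to X}\lesssim\Theta(E)$.
\end{pro}

We fix this $p_1$. The next condition excludes phonons confined between the
centers.

\begin{defi}
A finite set $C\subset\Z^N$ is \emph{non-trapping} if the matrix
$G^+_{C}(E)=(G^+(E;c-c'))_{c,c'\in C}$ is invertible for every $E\in\R$.
\end{defi}

\begin{lem}
Every finite subset of a hyperplane $\{x_1={\rm const}\}$ is non-trapping. So
is every set of $d$ points whose mutual distances exceed a constant depending
on $d$ and $N$.
\end{lem}

\begin{proof}
For $E\notin(0,4N)$ the matrix is definite, because $h-E$ has one sign. Let
$0<E<4N$ and $G^+_C\mu=0$. Then ${\rm Im}\,(\mu,G_C^+\mu)=0$, so the Fourier
transform $\hat\mu$ vanishes on the regular part of $\{h=E\}$. This surface has
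a point where $\partial_1h\ne0$. If $C$ lies in the hyperplane, $|\hat\mu|$
does not depend on $\xi_1$. Hence $\hat\mu$ vanishes on an open set, and
$\mu=0$. In particular $|G^+(E;0)|\gtrsim1$ on $[0,4N]$, and the second claim
follows by diagonal dominance.
\end{proof}

\subsection{Diophantine properties}
Let $\tau=d+1$ and $0<\gamma<1$. We denote by $DC_d(\gamma)$ the set of
$\omega\in\R^d$ such that, for all $k\in\Z^d\setminus\{0\}$,
\begin{equation}\label{DC}
|\omega\cdot k|\ge\gamma\jp k^{-\tau},\qquad
\fd(\omega\cdot k)\ge\gamma\jp k^{-\tau},\qquad
\Theta(E(\omega\cdot k))\le\gamma^{-1}\jp k^{\tau}.
\end{equation}
The last two inequalities also hold for $k=0$. The set depends on $\ep$. Note
that $\omega\cdot k$ is allowed to lie in the band.

We have $|E'|\ge1$ where $|E|\le16N$. By Chebyshev's inequality, the values of
$\omega\cdot k$ excluded by \eqref{DC} have measure $O(\gamma\jp k^{-\tau})$.
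Summing over $k$ we get, for every bounded interval $\Xi$,
\begin{equation}\label{measure}
{\rm meas}\,(\Xi^d\setminus DC_d(\gamma))\lesssim\gamma\qquad
\text{uniformly in }\ep .
\end{equation}

\section{Formulation of the results}

\subsection{The a posteriori theorem}
We describe the motion of $d$ centers by an embedding
$K(\theta)=(\theta+v(\theta),\Omega(\theta))$, with $v,\Omega:\T^d\to\mathbb C^d$.
Norms of $K$ are those of $(v,\Omega)$. For $\zeta=(\zeta^1,\zeta^2)$ let
$(\cJ\zeta)(\theta)=(\zeta^1(-\theta),-\zeta^2(-\theta))$. An embedding is
\emph{symmetric} if $v$ is real and odd and $\Omega$ is real and even. A
$2d\times d$ matrix function $Z$ is \emph{symmetric} if it is real and
$\cJ Z=-Z$, column by column.

The invariance equation is $\partial_\omega K=\cX(K)$, where the value of
$\cX(K)$ at $\theta$ depends on the whole function $K$. Below, $\cX_\sigma$ is
the linear response to perturbations of the form
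$e^{i\sigma t}\zeta(\theta+\omega t)$.

\begin{defi}\label{field}
A \emph{nonlocal reversible field} near a symmetric $K_0$, with constants
$(\rho_0,s,r,M)$, consists of functions $\cX(K)$ and linear operators
$\cX_\sigma(K)$, $\sigma\in\R$. For every $0<\rho\le\rho_0$ they depend
holomorphically on $K$ in the ball $\|K-K_0\|_{\rho,s}<r$, and there they
satisfy:
\begin{itemize}
\item[(F1)] $\|\cX(K)\|_\rho\le M$ and
$\|\cX_\sigma\zeta\|_\rho\le M\|\zeta\|_\rho$.
\item[(F2)] There are linear operators $\cX',\cX''$ such that, for
$|\sigma|\le1$,
\[
\|(\cX_\sigma-\cX_0-\sigma\cX'-\sigma^2\cX'')\zeta\|_\rho
\le M|\sigma|^{5/2}\|\zeta\|_{\rho,s}.
\]
\item[(F3)]
$D\cX(K)(e^{ik\cdot\theta}\zeta)=e^{ik\cdot\theta}\cX_{\omega\cdot k}\zeta$ and
$\cX_0\,\partial_{\theta_j}K=\partial_{\theta_j}(\cX(K))$.
\item[(F4)] If $K$ is symmetric, then $\cX(K)$ is real, $\cJ\cX(K)=\cX(K)$,
$\overline{\cX_\sigma\zeta}=\cX_{-\sigma}\bar\zeta$ and
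$\cJ\cX_\sigma=-\cX_{-\sigma}\cJ$.
\end{itemize}
\end{defi}

Let $\fS_\rho$ be the space of matrix symbols
$T(\theta,\sigma)=\sum_jT_j(\sigma)e^{ij\cdot\theta}$ with the norm
$\sup_\sigma\|T(\cdot,\sigma)\|_\rho$. We set
\begin{gather*}
\Op(T)a=\sum_kT(\theta,\omega\cdot k)a_ke^{ik\cdot\theta},\\
(T\#T')(\theta,\sigma)=\sum_jT(\theta,\sigma+\omega\cdot j)T'_j(\sigma)e^{ij\cdot\theta}.
\end{gather*}
Square symbols form a Banach algebra under $\#$, and $\Op$ is a homomorphism
into the operators bounded for $\|\cdot\|_\rho$.

Given a pair $(K,Z)$, let $\cL_\sigma=\partial_\omega+i\sigma-\cX_\sigma(K)$
and define the symbols
\begin{equation}\label{symbols}
P(\sigma)=\frac{\cL_\sigma-\cL_0}{i\sigma}DK,\qquad
\cM(\sigma)=\Big[-P(\sigma),\ \frac{P(\sigma)-P(0)}{i\sigma}
+\frac{\cL_\sigma-\cL_0}{i\sigma}Z\Big].
\end{equation}
By (F1) and (F2) they extend to $\sigma=0$, and they belong to $\fS_\rho$ if
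$\|K\|_{\rho,s+1}$ and $\|Z\|_{\rho,s}$ are finite. The two errors of the pair
are
\[
\cE_1=\partial_\omega K-\cX(K),\qquad \cE_2=P(0)+\cL_0Z .
\]
The matrix $Z$ plays the role of the derivative of the torus with respect to
the frequency. Invertibility of $\cM$ replaces the twist condition.

\begin{thm}\label{apost}
Assume that $|\omega\cdot k|\ge\gamma\jp k^{-\tau}$ for $k\ne0$. Let $\cX$ be a
nonlocal reversible field near $K_0$ with constants $(\rho_0,s,r,M)$, and let
$Z_0$ be symmetric. Assume that $\|K_0\|_{\rho_0,s+1}\le M$, that
$\|Z_0\|_{\rho_0,s}\le M$, and that $\cM(K_0,Z_0)$ has an inverse of norm at
most $M$ in $\fS_{\rho_0}$.

For $0<\rho'<\rho_0$ there are $e_*,M_*>0$, depending only on
$d,\gamma,\rho_0,\rho',s,r,M$, with the following property. If the errors of
$(K_0,Z_0)$ satisfy $e_0=\|\cE_1\|_{\rho_0}+\|\cE_2\|_{\rho_0}\le e_*$, then
there is a symmetric pair $(K,Z)$ with $\cE_1=\cE_2=0$ and
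\[
\|K-K_0\|_{\rho',s+1}+\|Z-Z_0\|_{\rho',s}\le M_*e_0 .
\]
Moreover $\cM(K,Z)$ is invertible in $\fS_{\rho'}$.
\end{thm}

\subsection{Breathers}
The main result of the paper is the following.

\begin{thm}\label{main}
Consider \eqref{KG} with $N\ge3$. Assume:
\begin{itemize}
\item[\bf H1] $W$ is real analytic and $W'(q)=q+f(q)$ with $f(q)=O(q^3)$.
\item[\bf H2] $\Xi\subset(0,\infty)$ is a compact interval of positive length
that contains none of the numbers $1/n$, $n\ge1$. For $\Omega$ near $\Xi$ the
equation $\ddot q+W'(q)=0$ has solutions $Q(\Omega t,\Omega)$, where
$Q(\varphi,\Omega)$ is real analytic, and $2\pi$-periodic and even in
$\varphi$. The map $(\varphi,\Omega)\mapsto(Q,\Omega\,\partial_\varphi Q)$ is a
diffeomorphism onto its image.
\end{itemize}
Then the following hold.

{\rm A)} Let $C$ be a non-trapping set of $d$ sites and let $0<\gamma<1$. There
are $\ep_0,M>0$ such that, for $\ep\le\ep_0$ and
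$\omega\in\Xi^d\cap DC_d(\gamma)$, there is a real analytic map $U:\T^d\to X$
for which $q(t)=U(\theta+\omega t)$ solves \eqref{KG} for every $\theta$, and
\[
\sup_\theta\Big\|U(\theta)-\sum_{c\in C}Q(\theta_c,\omega_c)\delta_c\Big\|_X\le M\ep .
\]
The excluded frequencies have measure $O(\gamma)$, uniformly in $\ep$.

{\rm B)} There are $\ep_*,M>0$ such that the following holds for $\ep\le\ep_*$.
Each $\Omega\in\Xi$ has a periodic breather $U^\Omega$ with
$|U^\Omega_x(\varphi)-Q(\varphi,\Omega)\delta_{x,0}|\le M\ep e^{-|x|}$. For
almost every $\omega\in\Xi^{\mathbb N}$, with respect to the product of the
normalized Lebesgue measures, and for every $\eta>0$, there are distinct
centers $c_1,c_2,\dots$ and a map
\[
U_x(\theta)=\sum_{n\ge1}U^{\omega_n}_{x-c_n}(\theta_n)
+\sum_{n\ge2}u^{(n)}_x(\theta_1,\dots,\theta_n),\qquad
\sum_{n\ge2}\|u^{(n)}\|_{X,\rho}\le\eta,
\]
such that $U(\theta+\omega t)$ solves \eqref{KG} for every
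$\theta\in\T^{\mathbb N}$. Here $\rho>0$ depends only on $W$ and $\Xi$. The sum
of the terms with $n\le d$ is also a solution, for every $d$.
\end{thm}

The last requirement in {\bf H2} is the usual twist condition: the frequency of
the closed orbits has non-zero derivative with respect to the energy. The
hypotheses hold for $W=q^2/2+q^4/4$ with any $\Xi\subset(1,\infty)$, and for
$W=1-\cos q$ with any $\Xi\subset(\frac1{n+1},\frac1n)$. In Part B the bound on
$\ep$ does not depend on the number of frequencies or on their Diophantine
constants.

\section{The Newton step and the proof of Theorem~\ref{apost}}

The scheme adapts the automatic reducibility of \cite{LGJV,FLS}. There the
second half of the frame is given by the symplectic form. Here it is the
unknown $Z$, and parity makes the averages vanish, as in reversible KAM theory.

In this section $\mu$ denotes exponents that depend only on $\tau$ and $s$. We
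consider $\rho'\le\rho\le\rho_0$ and symmetric pairs with
$\|K-K_0\|_{\rho,s+1}+\|Z-Z_0\|_{\rho,s}\le r_1$. The first and second
difference quotients of $\cX_\sigma(K)$ at $\sigma=0$ are holomorphic in $K$.
They are bounded from $\|\cdot\|_{\rho,s}$ to $\|\cdot\|_\rho$, uniformly in
$\sigma$. By Cauchy's estimates $\cM$ is therefore Lipschitz in $(K,Z)$. We fix
$r_1\le r/2$ so small that $\cM$ has an inverse of norm at most $2M$ in
$\fS_\rho$ for all these pairs. Let $e=\|\cE_1\|_\rho+\|\cE_2\|_\rho$.

\begin{lem}\label{linear}
For real $F$ with $\cJ F=F$ there is a real function $\cI F$ with
$\cJ\cI F=-\cI F$ such that, for $0<\delta<\rho$,
\[
\|\cI F\|_{\rho-\delta,s+1}\lesssim\delta^{-\mu}\|F\|_\rho,\qquad
\|\cL_0\cI F-F\|_{\rho-\delta}\lesssim\delta^{-\mu}e\|F\|_\rho .
\]
\end{lem}

\begin{proof}
By (F3) we have $\cL_0DK=D\cE_1$, and $\cL_0(Ta)=\Op(\cL_\sigma T)a$ for any
matrix function $T(\theta)$. Hence, for $a,y:\T^d\to\mathbb C^d$,
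\[
\cL_0(DK\,a+Zy)=(D\cE_1)a+\Op(P)\partial_\omega a+(\cL_0Z)y
+\Op\Big(\frac{\cL_\sigma-\cL_0}{i\sigma}Z\Big)\partial_\omega y .
\]
Suppose that $\partial_\omega a=y-g_1$ and $\partial_\omega y=g_2$. Since
$\Op(P)y=P(0)y+\Op\big(\frac{P(\sigma)-P(0)}{i\sigma}\big)\partial_\omega y$,
we obtain
\begin{equation}\label{reduc}
\cL_0(DK\,a+Zy)=\Op(\cM)(g_1,g_2)+(D\cE_1)a+\cE_2y .
\end{equation}
Let $(g_1,g_2)=\Op(\cM)^{-1}F$. We have $\cJ DK=DK$, $\cJ Z=-Z$ and
$\cJ\cL_\sigma=-\cL_{-\sigma}\cJ$. So $\Op(\cM)$ commutes with $\cJ$, and by
(F4) it preserves reality. Thus $g_1$ is even, and $g_2$ is odd and has zero
average. Put
\[
y={\rm avg}(g_1)+\partial_\omega^{-1}g_2,\qquad
a=\partial_\omega^{-1}(y-g_1),\qquad \cI F=DK\,a+Zy,
\]
where $\partial_\omega^{-1}$ gives the solution with zero average. Then $y$ is
even and $a$ is odd. The estimates follow from the Diophantine condition and
\eqref{reduc}.
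\end{proof}

\begin{proof}[Proof of Theorem~\ref{apost}]
The function $\cE_1$ and the columns of $\cE_2$ are real and fixed by $\cJ$.
Set $K_+=K-\cI\cE_1$, and assume that $\delta^{-\mu}e$ is small. By
Lemma~\ref{linear}, Taylor's formula and Cauchy's estimates,
\[
\|\cE_1(K_+)\|_{\rho-\delta}\lesssim\delta^{-\mu}e^2,\qquad
\|\cE_2(K_+,Z)\|_{\rho-\delta}\lesssim\delta^{-\mu}e .
\]
Now let $\cI_+$ be the operator of Lemma~\ref{linear} for the pair $(K_+,Z)$,
and set $Z_+=Z-\cI_+\cE_2(K_+,Z)$. The error $\cE_2$ is affine in $Z$ with
linear part $\cL_0$. So both errors of $(K_+,Z_+)$ are $O(\delta^{-\mu}e^2)$ in
the strip $\rho-2\delta$, and the pair has moved by $O(\delta^{-\mu}e)$.

We iterate with $\delta_n=2^{-n-2}(\rho_0-\rho')$, $n\ge0$. The errors satisfy
$e_{n+1}\le M_1^{n+1}e_n^2$ for a constant $M_1\ge1$, whence
$e_n\le(M_1^2e_0)^{2^n}$. If $e_0$ is small, the increments add up to
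$O(e_0)<r_1$. So every step is legitimate and the iteration converges in the
strip $\rho'$.
\end{proof}

\section{Solution of the linear equation on the resting sites}\label{sec:inverse}

For a finite set $C\subset\Z^N$ define
\[
(\cA_C(\lambda)w)_x=w_x\quad(x\in C),\qquad
(\cA_C(\lambda)w)_x=((-\Delta-E(\lambda))w)_x\quad(x\notin C).
\]
Inside the band this operator has many right inverses, and we exploit this
freedom. In this section operator norms without a subscript are from $Y$ to
$\ell^6$, and $b=4\sqrt N$.

\subsection{Admissible right inverses}

\begin{defi}
A family of operators $R(\lambda)=R(-\lambda)$ with real kernels $R(x,y)$ and
$\cA_C(\lambda)R(\lambda)=\Id$ on $Y$ is \emph{admissible} for $C$ if,
uniformly in $\lambda$:
\begin{itemize}
\item[(R1)] $\|R\|\lesssim1$ and
$\|R\|_{\ell^{p_1}\to X}\lesssim\Theta(E(\lambda))$.
\item[(R2)] The rows and columns are bounded in $\ell^5$, and
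$|R(x,y)|\lesssim\jp{x-y}^{-1/3}$.
\item[(R3)] There is $r_0$ such that, for every $S$,
$\|\one_{B(0,r)}R\,\one_{B(0,br)^c}\|\lesssim_Sr^{-S}$ whenever
$r\ge\max(r_0,\fd(\lambda)^{-2})$.
\item[(R4)] The entries are $C^3$ where $\fd>0$, and
$|\partial_\lambda^iR(x,y)|\lesssim((\jp x+\jp y)/\fd)^{5i}$ for $i\le3$.
\end{itemize}
\end{defi}

From (R2), H\"older's inequality and $Y\subset\ell^{11/9}$ we get
\begin{equation}\label{tails}
|(RF)_x|\lesssim r^{-1/33}\|F\|_Y\ \text{ if }F=0\text{ on }B(x,r),\qquad
\|\one_{B(y,r)^c}R(\cdot,y)\|_6\lesssim r^{-1/18}.
\end{equation}

Property (R3) says that distant sources are not felt near the centers. To
obtain it we propagate outgoing waves forward in time and incoming waves
backward. This decomposition goes back to Enss \cite{Enss}.

\begin{lem}\label{base}
A non-trapping set $C$ has an admissible $R$, with constants independent of
$\ep$. It satisfies
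\begin{equation}\label{poisson}
\|(R(\lambda)-\Id)\one_C\|_{\ell^\infty\to X}
\lesssim\ep\,\Theta(E(\lambda))/\fd(\lambda).
\end{equation}
For $|E|\ge16N$ we have $R=O(1)$ and $(R-\Id)\one_C=O(|E|^{-1})$ on the space
$\ell^1$ with weight $e^{|x|}$.
\end{lem}

\begin{proof}
{\bf Step 1: directional Green's functions.} Take a smooth function $\chi$ with
$\chi(t)=0$ for $t\le-1/b$ and $\chi(-t)=1-\chi(t)$. For
$\nu\in\{\pm e_1,\dots,\pm e_N\}$ let
\[
\psi_\nu=\chi\Big(\frac{\nu\cdot\nabla h}{|\nabla h|}\Big),\qquad
G^\nu=\psi_\nu G^++(1-\psi_\nu)G^-,
\]
where $\psi_\nu$ acts as a Fourier multiplier. Then $(-\Delta-E)G^\nu=\Id$. The
kernel is real, because $\psi_\nu(-\xi)=1-\psi_\nu(\xi)$.

We have $|\partial^\alpha\psi_\nu|\lesssim|\nabla h|^{-|\alpha|}$, and
$|\nabla h|$ is comparable to the distance to the finite critical set. By
Mikhlin's theorem and interpolation, $\psi_\nu$ is bounded on $\ell^{p,r}$ for
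$1<p<\infty$, and its kernel is $O(\jp z^{-N})$. So $G^\nu$ satisfies the
bounds of Proposition~\ref{resolvent}, with $\jp z^{-1/3}$ in place of
$\jp z^{-1/2}$.

{\bf Step 2: shadow and derivatives.} Let $\delta>0$ be the minimum of $1$ and
the distance from $E$ to the thresholds. Let $\beta$ be a smooth function of
$(h-E)/\delta$, equal to $1$ for $|h-E|\le\delta/4$ and to $0$ for
$|h-E|\ge\delta/2$. On its support $|\nabla h|\gtrsim\sqrt\delta\ge\delta$. The
multiplier $(1-\beta)G^\nu=(1-\beta)/(h-E)$ is smooth, and its kernel is
$O(\delta^{-1}(\delta|z|)^{-n})$ for every $n$. The kernel of
$\beta\psi_\nu G^+$ is
\begin{equation}\label{timeint}
\frac{i}{(2\pi)^N}\int_0^\infty e^{itE}\int_{\T^N}
e^{i(z\cdot\xi-th(\xi))}\beta\psi_\nu\,d\xi\,dt .
\end{equation}
The kernel of $\beta(1-\psi_\nu)G^-$ is the analogous integral over $t<0$.

In both integrals $t\nabla h\cdot\nu\ge-|t\nabla h|/b$ on the support. If
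$z\cdot\nu\le-2|z|/b$, it follows that $|z-t\nabla h|\gtrsim|z|+\delta|t|$.
Each integration by parts in $\xi$ then gains a factor
$(\delta(|z|+\delta|t|))^{-1}$. Hence, for every $n$,
\begin{equation}\label{shadow}
|G^\nu(E;z)|\lesssim_n\delta^{-2}(\delta|z|)^{-n}\qquad
\text{if }z\cdot\nu\le-2|z|/b .
\end{equation}

For arbitrary $z$, regard $e^{iz\cdot\xi}$ as part of the amplitude. The inner
integral in \eqref{timeint} is then $O(\min(1,(\jp z/\delta^2|t|)^n))$.
Differentiating in $E$ with $\beta$ frozen we get
\begin{equation}\label{derE}
|\partial_E^iG^\nu(E;z)|\lesssim(\jp z/\delta^2)^{i+1}\le(\jp z/\delta)^{4i},
\qquad i=1,2,3 .
\end{equation}
The same bound holds for $G^+$.

{\bf Step 3: definition of $R$.} Partition $\Z^N$ into sets $\Lambda_\nu$ on
which $y\cdot\nu\ge|y|/\sqrt N$. Put
\[
R_0=\sum_\nu G^\nu\one_{\Lambda_\nu},\qquad
\Pi={\rm Re}\,\big(G^+\one_C(G_C^+)^{-1}\one_C\big),\qquad
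R=\Pi+(\Id-\Pi)R_0\one_{C^c},
\]
where ${\rm Re}$ is the real part of the kernel. The sequence $\Pi F$ equals
$F$ on $C$ and solves the homogeneous equation off $C$. Hence $\cA_CR=\Id$.

For $|E|\le16N$ the matrix $(G^+_C)^{-1}$ is bounded, by continuity. For
$|E|\ge16N$ all the Green's functions coincide and are given by the Neumann
series. There $R$ is a convergent power series in $1/E$, also on the weighted
$\ell^1$, and $\Pi=\one_C+O(|E|^{-1})$. This gives (R1), (R2), the last
statement and, by \eqref{Elambda}, the bound \eqref{poisson}. Since
$\delta\ge\fd$, (R4) follows from \eqref{derE}, \eqref{Elambda} and the chain
rule.

Finally let $|x|\le r$, $|y|>br$ and $y\in\Lambda_\nu$. Then $z=x-y$ satisfies
$z\cdot\nu\le-3|y|/b\le-2|z|/b$. If $r\ge\fd^{-2}$, \eqref{shadow} gives
$|R_0(x,y)|\lesssim_n|y|^{1-n/2}$. This proves (R3), for any $r_0$ with
$C\subset B(0,r_0)$.
\end{proof}

\subsection{Adding a distant center}
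The constants in (R2)--(R4) deteriorate when a distant center is added. The
following weaker property will hold uniformly.

\begin{defi}\label{shield}
$R$ is \emph{shielded}, with exponents $(B_*,S)$ and constant $M$, if the
following holds for every $c\in C$ and every $L\ge M$. Let
$m=\lceil\log L\rceil$. There are finite sets
$B(c,1)\subset O_0\subset\dots\subset O_m$ and operators $R^\flat(\lambda)$
which, on $\{\fd(\lambda)\ge1/L\}$, are of class $C^3$ and satisfy
\begin{gather*}
\|\one_{O_j}R\,\one_{O_{j+1}^c}\|\le ML^{-S}\quad(j<m),\qquad
\|\one_{O_m}R\,\one_{O_m}-R^\flat\|\le ML^{-S},\\
\|\partial_\lambda^iR^\flat\|\le ML^{B_*}\quad(1\le i\le3).
\end{gather*}
\end{defi}

\begin{lem}\label{glue}
There is $B_*\ge1$, depending only on $N$, such that the following holds for
every $S$.

{\rm(i)} An admissible $R$ is shielded with exponents $(B_*,S)$. The constant
depends only on $S$, $C$ and the constants in {\rm(R1)--(R4)}.

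{\rm(ii)} Let $R^0$ be admissible for $C$ and let $D\le|c|\le2D$. Let $R^1$ be
the translate to $c$ of an admissible family for $\{0\}$. Put
\[
\alpha=1/(100N),\qquad A_1=B(c,D^\alpha),\qquad A_0=\Z^N\setminus A_1 .
\]
For large $D$ there is an admissible $R$ for $C\cup\{c\}$. It satisfies
{\rm(R1)} and is shielded with exponents $(B_*,S)$, both with constants
independent of $D$ and $c$. As $D\to\infty$,
\begin{equation}\label{split}
R=R^0\one_{A_0}+R^1\one_{A_1}+R',\qquad\|R'\|=o(1),\quad
\|R'\|_{\ell^{p_1}\to X}=o(1)\,\Theta,
\end{equation}
uniformly in $\lambda$.
\end{lem}

\begin{proof}
(i) Take $O_j=B(0,b^jL^2)$ and $R^\flat=\one_{O_m}R\one_{O_m}$. The radius of
$O_m$ is at most $L^{n_0-1}$, where $n_0=3+2\log b$. Apply (R3) and (R4).

(ii) Let $r_D=D^{\alpha^2}$, $\chi_0=\one_{B(0,r_D)}$ and
$\chi_1=\one_{B(c,r_D)}$. Define
\begin{align*}
\tilde R&=(1-\chi_1)R^0\one_{A_0}+(1-\chi_0)R^1\one_{A_1},\\
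H&=[\Delta,\chi_1]R^0\one_{A_0}+[\Delta,\chi_0]R^1\one_{A_1}.
\end{align*}
Then $\cA_{C\cup\{c\}}\tilde R=\Id+H$. The range of $H$ is supported in the set
$\Sigma$ of sites within distance $1$ of the two spheres of radius $r_D$. By
\eqref{tails}, the operators $H$, $\chi_1R^0\one_{A_0}$ and
$\chi_0R^1\one_{A_1}$ have norm $O(r_D^ND^{-\alpha/33})=o(1)$ from $Y$ to
$\ell^1$. We set
\begin{equation}\label{newR}
R=\tilde R(\Id+H)^{-1}=\tilde R-\tilde R\one_\Sigma(\Id+H\one_\Sigma)^{-1}H .
\end{equation}
This is a real right inverse, even in $\lambda$. It satisfies (R1) uniformly,
and \eqref{split}.

The last inverse in \eqref{newR} is a matrix of size $O(D^N)$ with bounded
entries. So (R2) holds, with a constant that depends on $D$. By Leibniz's rule
(R4) holds with a constant $O(D^{n_1})$, where $n_1$ depends only on $N$. For
$r\ge3D$, both $\one_{B(0,r)}\tilde R\one_{B(0,br)^c}$ and $H\one_{B(0,br)^c}$
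are uniformly bounded operators composed with
$\one_{B(0,r)}R^0\one_{B(0,br)^c}$, up to a factor $|\Sigma|\lesssim r^N$. So
(R3) holds with $r_0=3D$ and constants independent of $D$.

It remains to check the shielding. Suppose first that $L^{n_0}\le r_D$. For the
centers in $C$ use the sets $O_j$ and the operator $R^\flat$ that (i) gives for
$R^0$. Since $\one_{O_m}\tilde R=\one_{O_m}R^0\one_{A_0}$, we have
\[
\one_{O_m}(R-R^0)=-\one_{O_m}R^0\big[\one_{A_1}+\one_{A_0}H(\Id+H)^{-1}\big].
\]
The range of the bracket is supported in $|y|\ge r_D-1>bL^{n_0-1}$. By (R3) for
$R^0$ the right side is $O(L^{-S})$, and the required bounds follow. For the
center $c$ argue in the same way with $R^1$ and balls around $c$.

Suppose now that $L^{n_0}>r_D$, so that $D\le L^{n_0/\alpha^2}$. For all the
centers take $O_j=B(0,b^j(L^2+3D))$ and $R^\flat=\one_{O_m}R\one_{O_m}$, and
use (R3) and (R4) for $R$. Every power of $D$ that occurs is bounded by a power
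of $L$ that depends only on $N$.
\end{proof}

From now on $B_*$ is this number and $S=16B_*$.

\section{Reduction to an equation on the centers}

\subsection{The equations}
Let $\Gamma(\varphi,\Omega)$ be the vector field $\partial/\partial\dot q$
written in the coordinates of {\bf H2}. Its first component is even in
$\varphi$ and its second is odd. Fix $r_*>0$ such that $f$ is holomorphic for
$|q|\le4r_*$, and $Q,\Gamma$ are holomorphic for $|{\rm Im}\,\varphi|\le4r_*$,
${\rm dist}(\Omega,\Xi)\le4r_*$. All strips will have $\rho\le r_*$.

Let $|C|=d$, $\omega\in\Xi^d\cap DC_d(\gamma)$, and let $R$ be admissible for
$C$. We write $K_c=(\theta_c+v_c,\Omega_c)$ and
\begin{gather*}
(\cR_\sigma F)_k=R(\omega\cdot k+\sigma)F_k,\qquad
Q(K)=\sum_{c\in C}Q(K_c)\delta_c,\\
g(q)=\ep^{-1}f(\one_{C^c}q),\qquad V(q)=\ep^{-1}f'(\one_{C^c}q).
\end{gather*}
The function $t\mapsto q(\theta+\omega t)$ solves \eqref{KG} if
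\begin{gather}
q=\cR_0\big(Q(K)-g(q)\big),\label{outer}\\
\partial_\omega K_c=(\Omega_c,0)+\ep\,\Gamma(K_c)(\Delta q)_c=:\cX(K)_c,
\qquad c\in C.\label{inner}
\end{gather}
Indeed, applying $\cA_C$ to \eqref{outer} gives $q_c=Q(K_c)$ on $C$ and
\eqref{KG} off $C$, while \eqref{inner} is \eqref{KG} on $C$. With $V=V(q)$ we
define
\begin{equation}\label{Xsigma}
\begin{gathered}
(\cX_\sigma\zeta)_c=(\zeta^2_c,0)+\ep\,(D\Gamma(K_c)\zeta_c)(\Delta q)_c
+\ep\,\Gamma(K_c)(\Delta w_\sigma)_c,\\
w_\sigma=(\Id+\cR_\sigma V)^{-1}\cR_\sigma\big(DQ(K)\zeta\big).
\end{gathered}
\end{equation}

To control the inverse independently of the number of centers, we fix a finite
partition $\cP$ of $\Z^N$ and put
\[
\kappa_\rho(V)=\max_{A\in\cP}\sum_{A'\in\cP}\sum_{j\in\Z^d}e^{\rho|j|}
\sup_\lambda\|\one_{A'}R(\lambda)V_j\one_A\|_{\ell^6\to\ell^6}.
\]
For every $\sigma$, this bounds the norm of $\cR_\sigma V$ with respect to
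$\sum_{A\in\cP}\|\one_Aw\|_{\ell^6,\rho}$. By (R1) and \eqref{holder},
$\kappa_\rho(V)\lesssim\|V\|_{\ell^{3/2,\infty},\rho}$. We shall impose the
conditions
\begin{equation}\label{small}
\|v_c\|_\rho,\ \|\Omega_c-\omega_c\|_\rho,\
\|\one_{A\setminus C}\,q\|_{\ell^\infty,\rho}<r_*,\qquad
\kappa_\rho(V(q))<\tfrac12e^{-S},
\end{equation}
for all $c\in C$ and $A\in\cP$.

\subsection{Solution of the equation on the resting sites}
Let $s_0=2\tau S$, $s_1=s_0+\tau/\vartheta$ and $s=s_1+2\tau$. For solutions
and for sources we use
\[
\tn q_\rho=\|q\|_{X,\rho,s_0}+\|q\|_{\ell^6,\rho,s_1},\qquad
\tn F'_\rho=\|F\|_{\ell^{p_1},\rho,s_0+\tau}+\|F\|_{Y,\rho,s_1}.
\]
By (R1) and \eqref{DC} we have
\begin{equation}\label{Rbound}
\tn{\cR_0F}_\rho\lesssim\tn F'_\rho .
\end{equation}

The nonlinearity recovers the $\tau$ derivatives lost in the first norm. In a
product of $n\ge3$ harmonics of $u$, let $k'$ be the largest one, so that their
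sum $k$ has $\jp k\le n\jp{k'}$. Apply \eqref{holder} with $w=u_{k'}$, with two
other factors in $X$ and the rest in $\ell^\infty$. Note that
\begin{equation}\label{tame}
\jp{k'}^{s_0+\tau}\|w\|_X^{1-\vartheta}\|w\|_6^\vartheta
=\big(\jp{k'}^{s_0}\|w\|_X\big)^{1-\vartheta}\big(\jp{k'}^{s_1}\|w\|_6\big)^\vartheta .
\end{equation}
We get
$\tn{u^n}'_\rho\lesssim n^{s_1+1}\tn u_\rho^3\|u\|_{\ell^\infty,\rho}^{n-3}$.
Now sum the Taylor series of $f$ on each $A\in\cP$. In the region where all
$\|\one_{A\setminus C}q\|_{\ell^\infty,\rho}<3r_*$, the maps $g$ and $V$ are
holomorphic and, for every $t\ge0$,
\begin{equation}\label{nonlin}
\tn{g(q)}'_\rho\lesssim\ep^{-1}\tn{\one_{C^c}q}_\rho^3,\qquad
\|V(q)\|_{\ell^{3/2,\infty},\rho,t}\lesssim_t\ep^{-1}\|\one_{C^c}q\|^2_{X,\rho,t}.
\end{equation}

\begin{lem}\label{IFT}
Let $(K_0,q_0)$ satisfy \eqref{small} with $\rho=\rho_0$, and let
$\|K_0\|_{\rho_0,s}$ and $\|q_0\|_{X,\rho_0,s}$ be at most $M$. Put
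$\eta=\tn{q_0-\cR_0(Q(K_0)-g(q_0))}_{\rho_0}$. There is $r>0$ such that, if
$\eta<r$, $\rho\le\rho_0$ and $\|K-K_0\|_{\rho,s}<r$, then \eqref{outer} has a
locally unique solution $q(K)$. It is holomorphic in $K$, and
\[
\tn{q(K)-q_0}_\rho\lesssim\eta+\|K-K_0\|_{\rho,s},\qquad
\kappa_\rho(V(q(K)))\le e^{-S}.
\]
The constants depend only on $W,\Xi,N,\ep,\gamma,d,M,|\cP|$ and the constant in
{\rm(R1)}.
\end{lem}

\begin{proof}
Let $V=V(q_0)$. By \eqref{Rbound}, \eqref{nonlin} and the implicit function
theorem, it suffices to bound $(\Id+\cR_0V)^{-1}$ in the norm $\tn\cdot_\rho$.
Let $\tn w_\rho=1$. Let $a_n$ and $b_n$ be the norms of $(\cR_0V)^nw$ in
$\|\cdot\|_{X,\rho,s_0}$ and $\|\cdot\|_{\ell^6,\rho,s_1}$.

To estimate $b_n$, put the polynomial weight on the largest of the $n+1$
harmonics, and use $\kappa_\rho\le1/2$ for the other factors. This gives
$b_n\lesssim(n+1)^{s_1+1}2^{-n}$. By (R1), \eqref{DC}, \eqref{holder} and
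\eqref{tame},
\[
a_{n+1}\le M_1a_n^{1-\vartheta}b_n^\vartheta\le\tfrac12a_n+M_2b_n .
\]
Hence $\sum_n(a_n+b_n)\lesssim1$, and the Neumann series converges.
\end{proof}

\subsection{Regularity of the response}

\begin{lem}\label{taylor}
Let $R$ be shielded, $\kappa_\rho(V)\le e^{-S}$ and
$\|V\|_{\ell^{3/2,\infty},\rho,s_0}\le M$. Let $F$ be supported on $C$, with
$\|F\|_{\rho,s_0}\le1$, and let $c\in C$. Put
$w(\sigma)=\one_{B(c,1)}(\Id+\cR_\sigma V)^{-1}\cR_\sigma F$. Then there are
$w_1,w_2$ with
\[
\|w(\sigma)-w(0)-\sigma w_1-\sigma^2w_2\|_\rho\lesssim|\sigma|^{5/2},\qquad
|\sigma|\le1 .
\]
The constant depends only on $N,\gamma,d,M,|\cP|$ and the constants in
{\rm(R1)} and Definition~\ref{shield}.
\end{lem}

\begin{proof}
The function $w(\sigma)$ is the sum, over $n\ge0$ and $j_0,\dots,j_n\in\Z^d$,
of the terms
\[
(-1)^n\one_{B(c,1)}R(\lambda_n)V_{j_n}\cdots R(\lambda_1)V_{j_1}
R(\lambda_0)F_{j_0}\,e^{ik_n\cdot\theta},
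\]
where $k_i=j_0+\dots+j_i$ and $\lambda_i=\sigma+\omega\cdot k_i$. For large $L$
and $|\sigma|\le1/L$ we build an approximation $w^L(\sigma)$ in three steps.
Let $m=\lceil\log L\rceil$.

First we discard the terms with $n\ge m$. The error is
$O(\kappa_\rho^m)=O(L^{-S})$.

Next we discard the terms in which some $|j_i|>L^{1/(2\tau)}$. The error is
$O(L^{-s_0/(2\tau)})=O(L^{-S})$. In the remaining terms
$|k_i|\le mL^{1/(2\tau)}$. By \eqref{DC}, $\fd(\omega\cdot k_i)\ge2/L$ for
large $L$, and so $\fd(\lambda_i)\ge1/L$.

Finally, for $i=0,\dots,n$ in this order, we replace $R(\lambda_{n-i})$ by
$\one_{O_i}R^\flat(\lambda_{n-i})\one_{O_{i+1}}$. The $V_j$ are multiplication
operators, so when we reach $R(\lambda_{n-i})$ it already has $\one_{O_i}$ on
its left. By Definition~\ref{shield}, each replacement changes one factor by
$O(L^{-S})$. For the modified factors the quantity $\kappa_\rho$ is at most
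$e^{-S}+O(L^{-S})\le1/2$. The total error is therefore
$O(\sum_n(n+1)2^{-n}L^{-S})$.

Three derivatives in $\sigma$ affect at most three factors of each term. So,
for $|\sigma|\le1/L$,
\[
\|w-w^L\|_\rho\lesssim L^{-S},\qquad
\|\partial_\sigma^iw^L\|_\rho\lesssim L^{3B_*}\quad(i\le3).
\]
On $|\sigma|\le1/(2L)$ the function $w^{2L}-w^L$ is $O(L^{-S})$, and its third
derivative is $O(L^{3B_*})$. Interpolating on intervals of length
$L^{-(S+3B_*)/3}$, we find that its $C^{2,1/2}$ norm is
$O(L^{(15B_*-S)/6})=O(L^{-B_*/6})$. This is summable over dyadic $L$. Hence the
$w^L$, for dyadic $L$, are uniformly bounded in $C^{2,1/2}([-1/L,1/L])$.

The same interpolation shows that the derivatives of $w^{2L}-w^L$ of order at
most two are $O(L^{-10B_*/3})$. So the Taylor coefficients of $w^L$ at $0$, up
to order two, converge at the rate $L^{-3}$. For small $\sigma$ the claim
follows by choosing $L$ comparable to $1/|\sigma|$. For the other values it
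follows from the boundedness of $w$.
\end{proof}

\begin{pro}\label{isfield}
In the setting of Lemma~\ref{IFT}, assume that $R$ is shielded, $K_0$ is
symmetric, and $q_0$ is real and even. Then \eqref{inner} and \eqref{Xsigma},
with $q=q(K)$, define a nonlocal reversible field near $K_0$. Its constants
depend only on those in Lemmas~\ref{IFT} and~\ref{taylor}.
\end{pro}

\begin{proof}
Holomorphy and (F1) follow from the Neumann series, and (F2) is
Lemma~\ref{taylor}. Differentiating \eqref{outer} gives the first identity in
(F3). The operator $\cR_0$ commutes with translations in $\theta$. By local
uniqueness $q(K(\cdot+t))=q(K)(\cdot+t)$ for small $t\in\R^d$, and
differentiation at $t=0$ gives the second identity.

Since $R$ is real and even in $\lambda$, complex conjugation and the reflection
$\theta\mapsto-\theta$ both turn $\cR_\sigma$ into $\cR_{-\sigma}$. So $q(K)$
is real and even when $K$ is symmetric. Then (F4) follows from the parities of
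$Q$ and $\Gamma$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We first construct breathers for small $\ep$. We then show that a center can be
added at fixed $\ep$, and we pass to the limit. The inductive hypothesis is the
following.

\begin{defi}
A \emph{non-degenerate breather of width $\rho$} consists of a set $C$ of $d$
centers, a frequency $\omega\in\Xi^d\cap\bigcup_\gamma DC_d(\gamma)$, an
admissible $R$, a finite partition $\cP$, a symmetric pair $(K,Z)$ and a real
even function $q$, such that:
\begin{itemize}
\item $\|K\|_{\rho,s+1}$, $\|Z\|_{\rho,s}$ and $\tn q_\rho$ are finite, and
\eqref{small} holds;
\item \eqref{outer} and \eqref{inner} hold;
\item with $\cX_\sigma$ given by \eqref{Xsigma}, $\cE_2=0$ and $\cM$ is
invertible in $\fS_\rho$.
\end{itemize}
\end{defi}

The last condition makes sense by Lemma~\ref{glue}(i) and Lemma~\ref{taylor}.

\subsection{Quasi-periodic breathers (Part A of Theorem~\ref{main})}\label{sec:A}
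Take $R$ from Lemma~\ref{base}, the trivial partition, $\rho_0=r_*$,
$K_0(\theta)=(\theta,\omega)$ and $Z_0=(0,\Id)^\top$. In this subsection
constants may depend on $\gamma$ and $C$, but not on $\ep$ or $\omega$.

For $\rho\le\rho_0$ and $\|K-K_0\|_{\rho,s}<r_*$ write $q=Q(K)+u$, with $u=0$
on $C$. Equation \eqref{outer} becomes
\[
u=(\cR_0-\Id)Q(K)-\cR_0g(u).
\]
By \eqref{poisson}, \eqref{DC} and $s=s_1+2\tau$, the first term is $O(\ep)$ in
$\tn\cdot_\rho$. By \eqref{Rbound}, \eqref{nonlin} and Cauchy's estimates, on a
ball of radius $O(\ep)$ the second term is $O(\ep^2)$ and has Lipschitz
constant $O(\ep)$. So for small $\ep$ there is a unique solution in that ball.
It is holomorphic in $K$, and
\[
\tn u_\rho=O(\ep),\qquad\|V\|_{\ell^{3/2,\infty},\rho,s_0}=O(\ep),\qquad
\kappa_\rho(V)=O(\ep).
\]

The proof of Proposition~\ref{isfield} now shows that $\cX$ is a nonlocal
reversible field with constants independent of $\ep$. Because of the factors
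$\ep$ in \eqref{inner} and \eqref{Xsigma}, its difference from the field
$(\Omega,0)$ satisfies (F1) and (F2) with constant $O(\ep)$. For the field
$(\Omega,0)$ we have $P=DK_0=(\Id,0)^\top$ and $\cL_0Z_0=-DK_0$. Therefore
\[
\cE_1=O(\ep),\qquad\cE_2=O(\ep),\qquad\cM={\rm diag}(-\Id,\Id)+O(\ep).
\]
Theorem~\ref{apost} gives a non-degenerate breather of width $r_*/2$ with
$K-K_0=O(\ep)$. Taking $U=q(K)$ and recalling \eqref{measure}, we obtain
Part A.

Now let $C=\{0\}$. By {\bf H2} the numbers $|n\Omega|$, with $n\in\Z$ and
$\Omega\in\Xi$, stay away from $1$. So for small $\ep$ we have
$|E(n\Omega)|\gtrsim1/\ep$, and $\Xi\subset DC_1(\gamma)$ for a fixed $\gamma$.
By the last statement of Lemma~\ref{base}, the contraction above also works in
$\ell^1$ with weight $e^{|x|}$. Hence there is $\ep_*$ such that, for
$\ep\le\ep_*$, every $\Omega\in\Xi$ has a non-degenerate breather $U^\Omega$ of
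width $r_*/2$ with the decay stated in Part B. We fix $\ep\le\ep_*$ from now
on.

\subsection{The coupling lemma}

\begin{lem}\label{coupling}
Let $(C,\omega,R^0,\cP^0,K^0,Z^0,q^0)$ be a non-degenerate breather of width
$\rho_1\le r_*/2$. Let $\Omega\in\Xi$ be such that
$(\omega,\Omega)\in DC_{d+1}(\gamma)$ for some $\gamma$. Given $0<\rho'<\rho_1$
and $\eta>0$, there are $c\notin C$ and a non-degenerate breather of width
$\rho'$, with centers $C\cup\{c\}$ and frequency $(\omega,\Omega)$, such that
\[
\|q-q^0-U^\Omega_{\cdot-c}\|_{X,\rho'}\le\eta .
\]
\end{lem}

\begin{proof}
Let $R^1,K^1,Z^1,q^1$ be the data of $U^\Omega$ translated to $c$. We regard
all functions as functions on $\T^{d+1}$, and we use the exponents
$\tau,s_0,s_1,s$ of dimension $d+1$. Fix $\rho_0\in(\rho',\rho_1)$. In the
strip $\rho_0$ the data of both breathers have finite norms with every
polynomial weight. For $i=0,1$ let $V^i=V(q^i)$ and $F^i=Q(K^i)-g(q^i)$, each
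computed with its own set of centers. We take $D\le|c|\le2D$ and let
$D\to\infty$. Constants may depend on all the data above, but not on $D$ or
$c$.

{\bf Step 1: choice of the center.} The sequence
$a(x)=\sum_je^{\rho_0|j|}|V^0_j(x)|$ belongs to $\ell^{3/2,\infty}$. So its sum
over $B(0,3D)$ is $O(D^{N/3})$. Averaging over $D\le|c|\le2D$ we find $c$ such
that
\begin{equation}\label{choice}
\sum_{x\in B(c,\sqrt D)}a(x)\lesssim D^{-N}D^{N/2}D^{N/3}=o(1).
\end{equation}
Let $R,A_0,A_1$ be given by Lemma~\ref{glue}(ii). Put
\begin{gather*}
\cP=\{A\cap A_0:A\in\cP^0\}\cup\{A_1\},\\
K_0=K^0\oplus K^1,\qquad Z_0=Z^0\oplus Z^1,\qquad q_0=q^0+q^1 .
\end{gather*}

{\bf Step 2: the error in \eqref{outer}.} Each harmonic of $q^0$ tends to zero
at infinity, and $q^1$ decays exponentially away from $c$. Let $B'$ be a ball
around $c$ whose radius tends to infinity slowly enough. By dominated
convergence, $\one_{B'}q^0$ and $(1-\one_{B'})q^1$ are $o(1)$ in
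$\tn\cdot_{\rho_0}$. Up to these errors $q^0$ and $q^1$ have disjoint supports.
Also $\one_{A_1}q^0$ and $\one_{A_0}q^1$ are $o(1)$ in
$\|\cdot\|_{\ell^\infty,\rho_0}$. So the first three conditions in
\eqref{small} hold for $(K_0,q_0)$, with a margin independent of $D$. Since $g$
and $V$ act site by site and are locally Lipschitz,
\[
\tn{Q(K_0)-g(q_0)-F^0-F^1}'_{\rho_0}=o(1),\qquad
\|V(q_0)-V^0-V^1\|_{\ell^{3/2,\infty},\rho_0}=o(1).
\]
Finitely supported sequences are dense in $\ell^{p_1}$ and in $Y$. Hence
$\one_{A_1}F^0$ and $\one_{A_0}F^1$ are $o(1)$ in $\tn\cdot'_{\rho_0}$. From
\eqref{split} and the equations \eqref{outer} for $q^0$ and $q^1$ we conclude
that
\[
\tn{q_0-\cR_0(Q(K_0)-g(q_0))}_{\rho_0}=o(1).
\]

{\bf Step 3: the linearized operator decouples.} Write $T_j\simeq T_j'$ if
\[
\sum_je^{\rho_0|j|}\sup_\lambda\|T_j-T'_j\|_{\ell^6\to\ell^6}=o(1).
\]
We claim that
\begin{equation}\label{blocks}
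RV^i_j\simeq R^iV^i_j\simeq\one_{A_i}R^iV_j^i\one_{A_i},\qquad i=0,1 .
\end{equation}
For $i=0$, \eqref{choice} allows us to assume that $V^0$ vanishes on
$B(c,\sqrt D)\supset A_1$. The first relation is then \eqref{split}. The second
follows from \eqref{tails}, since $|A_1|D^{-1/66}\lesssim D^{1/100-1/66}$. For
$i=1$ we approximate $V^1$ by its restriction to a ball of fixed radius around
$c$. We then use \eqref{split} and the second bound in \eqref{tails}.

By \eqref{blocks} and the choice of $\cP$, $\kappa_{\rho_0}(V(q_0))$ is at most
the larger of the corresponding quantities for the two breathers, plus $o(1)$.
So all of \eqref{small} holds, with a margin independent of $D$. By
Lemma~\ref{glue}(ii), Lemma~\ref{IFT} and Proposition~\ref{isfield}, we obtain
a nonlocal reversible field near $K_0$ \emph{with constants independent of
$D$}. Moreover $\tn{q(K_0)-q_0}_{\rho_0}=o(1)$.

{\bf Step 4: the hypotheses of Theorem~\ref{apost}.} Near each center, $q(K_0)$
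differs by $o(1)$ from the corresponding $q^i$. So $\cE_1(K_0)=o(1)$.

Let $F$ be a source supported on the centers of breather $i$. By \eqref{split}
and \eqref{tails}, $RF$ and $R^iF$ both equal $\one_{A_i}R^iF+o(1)\|F\|$ in
$\ell^6$. Insert this and \eqref{blocks} in the Neumann series for $w_\sigma$,
which converges uniformly. For each column $\zeta$ of $DK_0$ or of $Z_0$ we get
\[
\sup_\sigma\|\phi(\sigma)\|_{\rho_0}=:\eta_D=o(1),\qquad
\phi(\sigma)=\cX_\sigma(K_0)\zeta-(\cX^0_\sigma\oplus\cX^1_\sigma)\zeta .
\]
By Lemma~\ref{taylor},
$\phi(\sigma)=\phi(0)+\sigma\phi_1+\sigma^2\phi_2+O(|\sigma|^{5/2})$, uniformly
in $D$. Evaluating at $\sigma=\pm\eta_D^{2/5}$ gives $\phi_1=O(\eta_D^{3/5})$
and $\phi_2=O(\eta_D^{1/5})$. Use the expansion for $|\sigma|\le\eta_D^{2/5}$
and the bound $\eta_D$ for the other values. We find that the first and second
difference quotients of $\phi$ at $0$ are $O(\eta_D^{1/5})$, uniformly in
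$\sigma$. By \eqref{symbols}, after reordering the coordinates,
\[
\cE_2(K_0,Z_0)=o(1),\qquad
\cM(K_0,Z_0)=\cM^0\oplus\cM^1+o(1)\quad\text{in }\fS_{\rho_0}.
\]
The symbol $\cM^0\oplus\cM^1$ is invertible and does not depend on $D$.

So Theorem~\ref{apost} applies for large $D$. It gives an exact pair
$(K,Z)=(K_0,Z_0)+o(1)$ with $\cM$ invertible in $\fS_{\rho'}$. The function
$q=q(K)$ satisfies $\tn{q-q_0}_{\rho'}=o(1)$, and the strict inequalities
\eqref{small} persist.
\end{proof}

\subsection{Passage to the limit (Part B of Theorem~\ref{main})}
By \eqref{measure}, for almost every $\omega\in\Xi^{\mathbb N}$ and every $n$
the vector $(\omega_1,\dots,\omega_n)$ belongs to $DC_n(\gamma_n)$ for some
$\gamma_n>0$. Start from $U^{\omega_1}$ and $c_1=0$. Apply
Lemma~\ref{coupling} repeatedly, with widths that decrease strictly to
$\rho=r_*/4$ and with tolerances $2^{-n}\eta$. We obtain distinct centers $c_n$
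and exact solutions
\[
q^{(n)}=q^{(n-1)}+U^{\omega_n}_{\cdot-c_n}+u^{(n)},\qquad
\|u^{(n)}\|_{X,\rho}\le2^{-n}\eta .
\]
The sums $\sum_ne^{-|x-c_n|}$ are bounded uniformly in $x$. So, for each $x$,
$q^{(n)}_x$ converges uniformly on $\T^{\mathbb N}$ to the function $U_x$ of
the statement. Equation \eqref{KG} at $x$ involves only $x$ and its neighbors.
Hence the second time derivatives of $q_x^{(n)}(\theta+\omega t)$ converge
uniformly as well, and $U(\theta+\omega t)$ solves \eqref{KG}. \qed

\appendix
\section{Estimates for the lattice resolvent}\label{app}

We prove Proposition~\ref{resolvent}. For $N=3$ the uniform bound
$\ell^{6/5}\to\ell^6$ is due to Taira \cite{Taira}. We need its Lorentz
version, which we obtain by the method of Keel and Tao \cite{KT}. Bessel
functions were used for lattice resolvents in \cite{KM}. The Euclidean
counterpart of (b) is due to Guti\'errez \cite{Gut}.

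We use Bourgain's summation lemma; see \cite[Section 6]{CSWW}. Suppose that
$\|G_T\|_{\ell^{p_i}\to\ell^{r_i}}\le MT^{a_i}$ for dyadic $T$ and two pairs of
exponents, with $a_0<0<a_1$. Let $(p,r)$ be the interpolated pair at which the
power of $T$ vanishes. Then $\sum_TG_T$ maps $\ell^{p,1}$ to $\ell^{r,\infty}$
with norm $O(M)$. If the two source exponents coincide, it maps $\ell^p$ to
$\ell^{r,\infty}$.

\subsection{Bessel functions}
It suffices to treat $G^+$. With $n_j=|x_j|$ and $\mu=E/2-N$,
\begin{equation}\label{bessel}
G^+(E;x)=\tfrac12\,i^{1+n_1+\dots+n_N}\int_0^\infty e^{i\mu t}\prod_{j=1}^NJ_{n_j}(t)\,dt .
\end{equation}
Let $\phi_n(t)=\int_n^t\sqrt{1-n^2/s^2}\,ds$. We use two classical facts.
\begin{itemize}
\item[(J1)] For $t>n$,
$J_n(t)=(t^2-n^2)^{-1/4}{\rm Re}\,(b_n(t)e^{i\phi_n(t)})$, where the supremum
and the total variation of $b_n$ are bounded uniformly in $n$.
\item[(J2)] For $n\ge1$ and $0<t\le n+1$,
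$|J_n(t)|\lesssim n^{-1/3}\exp(-c_0(n-t)n^{-1/3})$, with $c_0>0$.
\end{itemize}
The second follows from the uniform Airy asymptotics \cite[\S10.20]{DLMF}. For
the first, write $J_n+iY_n=M_ne^{i\theta_n}$. The function
$(t^2-n^2)^{1/2}M_n^2$ increases to $2/\pi$ \cite[\S13.74]{Wat}. The Wronskian
gives $\theta_n'=2/(\pi tM_n^2)\ge\phi_n'$. So $\theta_n-\phi_n$ increases,
from a value at least $-\pi/2$ to its limit $-\pi/4$.

Let $T\ge2$ and $t\in[T,2T]$. By (J1) and (J2),
$|J_n(t)|\lesssim(T+n)^{-1/4}\jp{t-n}^{-1/4}$. Hence, for $2<r<4$,
\begin{equation}\label{Jsums}
\int_T^{2T}|J_n|^3dt\lesssim T^{-1/2},\qquad\sum_n|J_n(t)|^r\lesssim T^{1-r/2}.
\end{equation}
From (J2) we also get
\begin{equation}\label{Jturn}
\int_0^{n+1}|J_n|\,dt\lesssim1,\qquad\sum_{n\ge t-1}|J_n(t)|\lesssim1 .
\end{equation}

For dyadic $T\ge2$ let $G_T$ be the part of \eqref{bessel} with $t\in[T,2T]$.
The part with $t\le2$ has a kernel bounded in $\ell^1$ and needs no further
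discussion.

\subsection{Proof of Proposition~\ref{resolvent}(a)}
By \eqref{Jsums}, H\"older's inequality and $|J_n|\le1$ we have
$|G_T(x)|\lesssim T^{-1/2}$. By (J2), the terms with $4T\le\max n_j$ decay
rapidly in $x$. This gives the continuity in $E$ and the pointwise bound.

The propagator is unitary, so $\|G_T\|_{2\to2}\le T$. Put $\alpha=1/p-1/2$ and
$\beta=1/2-1/r$. By interpolation, the bound
\begin{equation}\label{KTbound}
\|G_T\|_{p\to r}\lesssim T^{1-3(\alpha+\beta)/2}
\end{equation}
holds for $0\le\alpha=\beta\le1/2$. It remains true if a bounded function of
$t$ is inserted in the integral. The operator $G_T^*G_T$ is an integral of the
same propagator over $|t|\le T$, with a weight at most $T$. Hence
$\|G_T\|^2_{p\to2}\lesssim T\sum_{T'}T'^{\,1-3\alpha}$, the sum being over
dyadic $1\le T'\le T$. This gives
\begin{equation}\label{ST}
\|G_T\|_{7/6\to2}\lesssim T^{1/2}.
\end{equation}
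It also gives \eqref{KTbound} for $\beta=0$ and $0\le\alpha<1/3$, and by
duality with $\alpha$ and $\beta$ exchanged.

So \eqref{KTbound} holds inside the quadrilateral with vertices $(0,0)$,
$(\frac13,0)$, $(\frac12,\frac12)$, $(0,\frac13)$. By the summation lemma,
$G^+$ maps $\ell^{p,1}$ to $\ell^{r,\infty}$ for $1/p-1/r=2/3$ and $4<r<12$.
Real interpolation gives $\ell^{p,r}\to\ell^r$ for these exponents. Take $r=6$
and $r=5$.

\subsection{Proof of Proposition~\ref{resolvent}(b)}
Let $a(r)=N/r-(N-1)/2$. Then $a(2)=1/2$ and $a(p_N)=0$. We shall find a locally
integrable $\Theta\ge1$ such that, for all dyadic $T$,
\begin{equation}\label{sharp}
\|G_T(E;\cdot)\|_{7/2}\lesssim\Theta(E)\,T^{a(7/2)} .
\end{equation}
Interpolating with \eqref{ST}, we get $p_1>1$ such that
$\|G_T\|_{p_1\to r}\lesssim\Theta\,T^{a(r)}$ for all $2\le r\le13/4$. Since
$2<p_N\le3$, the summation lemma gives (b). For $|E|\ge16N$ the Neumann series
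allows us to take $\Theta=1$.

It remains to prove \eqref{sharp}. Let $r=7/2$ and $n_*=\max n_j$.

{\bf Step 1: the times $t\le n_*+1$.} Suppose that $n_*=n_1$. By \eqref{Jturn}
and H\"older's inequality, the $r$-th power of this part of $G_T(x)$ is at most
a constant times
\[
\int_T^{2T}\one_{t\le n_1+1}|J_{n_1}(t)|\prod_{j\ge2}|J_{n_j}(t)|^r\,dt .
\]
By \eqref{Jsums} and \eqref{Jturn}, the sum over $x$ is
$O(T\cdot T^{(N-1)(1-r/2)})=O(T^{ra(r)})$.

{\bf Step 2: the times $t>n_*+1$.} By (J1) the integrand is a sum of $2^N$
terms with phases $\mu t+\sum_j\pm\phi_{n_j}(t)$. Fix the signs. For
$y\in[0,2]^N$ and $s\in[1,2]$ with $s>\max y_j$, put
\[
A(s,y)=\prod_j(s^2-y_j^2)^{-1/4},\qquad\Psi(s,y)=\sum_j\pm\phi_{y_j}(s).
\]
Define the maximal function
\[
\Lambda(\mu,y)=\sup_{T>0}\ \sup_I\ T^{1/2}\Big|\int_IA\,e^{iT(\mu s+\Psi)}ds\Big|,
\]
where $I$ runs over the intervals of such $s$.

Let $m_j\in[n_j,n_j+1]$ be real numbers. For $t>n_*+1$ the functions
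$(t^2-m_j^2)/(t^2-n_j^2)\in[0,1]$ and $\phi_{n_j}-\phi_{m_j}\in[0,\pi/2]$ are
monotone in $t$. So we may replace $n_j$ by $m_j$ in the amplitude and in the
phase, at the cost of a factor of uniformly bounded variation. We remove this
factor and the $b_{n_j}$ by an integration by parts, and we rescale $t=Ts$. The
term is then at most a constant times $T^{(1-N)/2}\Lambda(\mu,m/T)$.

Average the $r$-th power over $m$ and sum over $x$. The result is at most a
constant times $T^{ra(r)}\int\Lambda(\mu,y)^rdy$. So \eqref{sharp} follows once
we know that $\Lambda\in L^r(d\mu\,dy)$.

{\bf Step 3: the maximal function.} For dyadic $\alpha\gtrsim1$ and $\varrho>0$
let $\Sigma_{\alpha,\varrho}$ be the set of $(s,y)$ where $\alpha\le A<2\alpha$
and $\varrho\le|\partial_s^2\Psi|<2\varrho$. This set is semialgebraic of
bounded complexity. So its section at $y$ is a union of a bounded number of
intervals $I$. On each of them $A$ and $\partial_s\Psi$ are monotone, and
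$|\partial_s\Psi(I)|\le2\varrho|I|$.

Let $\delta$ be the distance from $-\mu$ to $\partial_s\Psi(I)$. By van der
Corput's lemmas, the contribution of $I$ to $\Lambda$ is at most a constant
times
\[
\sup_T\ \alpha T^{1/2}\min\big((T\varrho)^{-1/2},|I|,(T\delta)^{-1}\big)
\le\alpha\min\big(\varrho^{-1/2},(|I|/\delta)^{1/2}\big).
\]
The integral in $\mu$ of the $r$-th power of this bound is
$O(\alpha^r\varrho^{1-r/2}|I|)$. Therefore
\begin{equation}\label{Lambda}
\|\Lambda\|_{L^r}\lesssim\sum_{\alpha,\varrho}
\big(\alpha^{7/2}\varrho^{-3/4}\,{\rm meas}\,\Sigma_{\alpha,\varrho}\big)^{2/7}.
\end{equation}

Write $y_j=s\eta_j$. Then
\[
A=s^{-N/2}\prod_j(1-\eta_j^2)^{-1/4},\qquad
s\,\partial_s^2\Psi=\sum_j\pm z(\eta_j),\qquad
z(\eta)=\frac{\eta^2}{\sqrt{1-\eta^2}}.
\]
In particular $\partial_s^2\Psi\ne0$ almost everywhere, so nothing was omitted
in \eqref{Lambda}. The finite measure $(1-\eta^2)^{-15/16}d\eta$ on $(0,1)$ is
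mapped by $z$ to a measure with density $O(1+z^{-1/2})$. This density belongs
to $L^1\cap L^{3/2}$. By Young's inequality, a convolution of $N\ge3$ such
densities or their reflections is bounded. So under the finite measure
$A^{15/4}ds\,dy$ the variable $s\,\partial_s^2\Psi$ has a bounded density.
Hence
\[
{\rm meas}\,\Sigma_{\alpha,\varrho}\lesssim\alpha^{-15/4}\min(1,\varrho),
\]
and the series \eqref{Lambda} converges. \qed

\end{document}
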